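\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\def\C{\mathbb C} \def\R{\mathbb R} \def\Z{\mathbb Z} \def\Q{\mathbb Q}
\def\P{\mathbb P} \def\A{\mathbb A}
\def\cO{\mathcal O} \def\cX{\mathcal X} \def\cZ{\mathcal Z}
\def\wl#1{\overline{#1}}
\def\alg{\mathrm{alg}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Algebraic models with few algebraic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

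\begin{abstract}
We determine how the algebraic complex vector bundles vary among the real
algebraic models of a closed manifold $M$. The subgroups of $K(M)$ which
occur are exactly the $\lambda$-subrings containing the complexified
tangent bundle.

For $k\leq\frac12\dim M$ we show that a subgroup of $H^k(M,\Z/2)$ which
is algebraic on some model is the full group of algebraic classes of a
model if and only if it contains the polynomials of degree $k$ in the
Stiefel--Whitney classes of $M$. The analogue for complex cycles holds in
all degrees.
\end{abstract}

\maketitle

\section*{Introduction}

A closed connected smooth manifold $M$ of dimension $n$ is the real locus
of a smooth real algebraic variety \cite{Na,To}. Such an algebraic model
is far from unique, and which vector bundles and cohomology classes on $M$
are algebraic depends on the model. The problem of describing this
dependence goes back to \cite{BBK,BK1}; see also \cite{Ku1,Ku2}. Complete
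answers are known in low dimension or low codimension. We solve the
problem for complex vector bundles, and we extend the answers for
cohomology classes up to the middle dimension.

One part of the problem is to make given objects algebraic. This can
always be done for vector bundles \cite{BT}, but not for cohomology
classes \cite{BD,Be2}. Our subject is the other part, which is to get rid
of all the remaining objects. Bochnak and Kucharz found the possible
groups of algebraic classes modulo $2$ in codimension one for $n\geq3$
\cite{BK1}, and in codimension two for orientable manifolds with $n\geq5$
\cite{BK3}. Kucharz obtained partial results in higher codimension
\cite{Ku1}, and prescribed the first two groups simultaneously for certain
spin manifolds \cite{Ku2}. The $K$-theory of models of surfaces and
threefolds is studied in \cite{BK2}, and classes of complex cycles in
\cite{BBK,Ku3}.

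The tangent bundle is algebraic on every model, and so is everything made
from it. We show that nothing else is forced. A subgroup of the complex
$K$-group $K(M)$ is the group of algebraic classes of a model if and only
if it is a $\lambda$-subring containing $TM\otimes\C$
(Theorem \ref{thmK}). For $k\leq n/2$, every subgroup of $H^k(M,\Z/2)$
which lies between the polynomials in the Stiefel--Whitney classes and the
algebraic classes of some model is exactly the group of algebraic classes
of another model (Theorem \ref{thmH}). The same holds for the integral
classes of complex cycles, in all degrees. We do not settle the case of
real cycles of codimension $n/2<k<n$.

The method comes from Stevens' construction of non-embeddable $1$-convex
manifolds \cite{St}. He adds a very general term of high degree to the
equation of a threefold singularity. The germ survives by finite
determinacy, while the theorems of Grothendieck--Lefschetz and
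Noether--Lefschetz remove the unwanted divisor classes. For us the compact
real locus plays the part of the germ, and transversality that of finite
determinacy. We write a given model as a complete intersection in a
variety which has the cohomology of a Grassmannian in low degrees. Then we
perturb the equations, keeping in the base locus the cycles which are to
survive. Lefschetz theorems were applied to real complete intersections
already in \cite{BBK}, and very general complete intersections and linkage
are used in \cite{Be1}. The shape of Theorem \ref{thmH} is that of the
conjecture of Srinivas and Koll\'ar on local class groups
\cite[Conjecture 6]{Ko}.

Section 1 contains the definitions, the results we quote and the precise
statements. In Section 2 we prove the Noether--Lefschetz theorem we need,
which has to allow open varieties and any codimension. The models are
constructed in Section 3. We close with the examples of the complex
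projective plane and the real projective spaces.

\section{Algebraic classes on algebraic models}

Throughout, $M$ is a closed connected smooth manifold of dimension
$n\geq1$. Subvarieties are irreducible, and the cohomology of a complex
variety is that of its complex points.

\begin{defn}
An \textit{algebraic model} of $M$ is a smooth irreducible
quasi-projective variety $X$ over $\R$, together with a diffeomorphism
$X(\R)\cong M$.
\end{defn}

\begin{defn}
For a model $X$ we denote by
\[
H^k_\alg(X)\subset H^k(M,\Z/2),\qquad
H^{2k}_\C(X)\subset H^{2k}(M,\Z),\qquad
K_\alg(X)\subset K(M)
\]
the following groups. The first is the image of the Borel--Haefliger map
$\cl_\R\colon\CH^k(X)\to H^k(M,\Z/2)$. The second consists of the
restrictions to $M$ of the classes of algebraic cycles on $X_\C$. The
third is the image of $K_0(X_\C)$ in the topological $K$-group of complex
vector bundles on $M$.
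\end{defn}

These groups do not change if $X$ is replaced by a Zariski neighbourhood
of $X(\R)$, because $\CH^k$ and $K_0$ of a smooth variety surject onto
those of an open subset. Such a neighbourhood can be taken affine, by
inverting sums of squares. One can also make $X$ projective, by resolution
of singularities. So we get the same groups as with nonsingular real
algebraic sets. A complex vector bundle on $M$ has an algebraic structure
in the sense of \cite[Chapter 12]{BCR} exactly if its class lies in
$K_\alg(X)$.

We call a set of cohomology classes \textit{realisable} if it is contained
in $H^*_\alg(X)$, respectively in $H^*_\C(X)$, for one model $X$. The basic
existence result is the relative Nash--Tognoli theorem.

\begin{theorem}[{\cite{BT}, \cite[\S\S2.7--2.8]{AK}}]\label{NT}
Let $Y$ be a smooth projective real variety such that $H_*(Y(\R),\Z/2)$ is
spanned by real loci of subvarieties. Then every continuous map
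$M\to Y(\R)$ is homotopic to the restriction of a morphism $U\to Y$, for
some model $U$ of $M$.
\end{theorem}

The hypothesis holds for products of Grassmannians and of Weil
restrictions of complex Grassmannians, because of the Schubert cells.
Therefore any finite set of real and complex vector bundles on $M$ extends
to algebraic bundles on $U$ and $U_\C$ for a suitable model $U$. The
classes modulo $2$ of all closed submanifolds of $M$ also form a
realisable set \cite{BT,AK1}.

We need some facts about $\cl_\R$; see \cite[\S1.6]{BW}. It is compatible
with products and pull-backs, and sends the Chern classes of an algebraic
vector bundle to the Stiefel--Whitney classes of its real points. Let
$\Gamma$ be the Galois group of $\C/\R$. For a smooth real variety $X$
there is an equivariant cycle class
$\cl_\Gamma\colon\CH^k(X)\to H^{2k}_\Gamma(X(\C),\Z/2)$, which lifts the
usual class modulo $2$. As $\Gamma$ acts trivially on $X(\R)$, there is a
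natural map
\begin{equation}\label{component}
H^{2k}_\Gamma(X(\C),\Z/2)\to H^{2k}_\Gamma(X(\R),\Z/2)
=\bigoplus_{i\leq 2k}H^i(X(\R),\Z/2)\to H^k(X(\R),\Z/2)\;.
\end{equation}
It sends $\cl_\Gamma(Z)$ to $\cl_\R(Z)$.

Let $\SW^*(M)\subset H^*(M,\Z/2)$ be the subring generated by the
Stiefel--Whitney classes of $M$, and let $\Ch^*(M)\subset H^*(M,\Z)$ be
the subring generated by the Chern classes of $TM\otimes\C$. They are
contained in $H^*_\alg(X)$ and $H^*_\C(X)$ for every model. In low
codimension the following is known.

\begin{theorem}[\cite{BK1,BK3}]\label{BK}
If $n\geq3$, a subgroup of $H^1(M,\Z/2)$ is of the form $H^1_\alg(X)$ if
and only if it contains $w_1(M)$. If $n\geq5$ and $M$ is orientable, a
subgroup of $H^2(M,\Z/2)$ is of the form $H^2_\alg(X)$ if and only if it
contains $w_2(M)$ and consists of second Stiefel--Whitney classes of
vector bundles.
\end{theorem}

Here are our main results. Subrings always contain $1$.

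\begin{theorem}\label{thmK}
A subgroup $A\subset K(M)$ equals $K_\alg(X)$ for some model $X$ of $M$ if
and only if it is a $\lambda$-subring containing the class of
$TM\otimes\C$.
\end{theorem}

\begin{theorem}\label{thmH}
Let $1\leq k\leq n/2$.
\begin{enumerate}
\item A subgroup $G\subset H^k(M,\Z/2)$ equals $H^k_\alg(X)$ for some
model $X$ if and only if it is realisable and contains $\SW^k(M)$.
\item A subgroup $G\subset H^{2k}(M,\Z)$ equals $H^{2k}_\C(X)$ for some
model $X$ if and only if it is realisable and contains $\Ch^{2k}(M)$.
\end{enumerate}
\end{theorem}

In (2) the bound on $k$ is no restriction, as the cohomology of $M$
vanishes above degree $n$. In both theorems the conditions are clearly
necessary.

\section{Very general complete intersections}

In this section $P$ is a smooth irreducible rational quasi-projective
complex variety of dimension $n+r$, with $n,r\geq1$.

\begin{defn}
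A finite-dimensional subspace $\Lambda\subset\cO(P)$ is \textit{large} if
\begin{enumerate}
\item it has no common zeros and defines a locally closed embedding
$P\to\P(\Lambda^*)$;
\item there are a non-zero $g\in\cO(P)$ and algebraically independent
$x_1,\dots,x_{n+r}\in\cO(P)$ such that $g\,\varphi(x_1,\dots,x_{n+r})$
lies in $\Lambda$ for all polynomials $\varphi$ of degree at most $n+r+1$.
\end{enumerate}
\end{defn}

We fix a large $\Lambda$. For $F\in\Lambda^r$ let $X_F\subset P$ be the
zero scheme of $F$. It is a linear section of $P$, so the theorems of
Bertini and of Lefschetz for quasi-projective varieties apply.

\begin{prop}[{\cite[Part II, \S1.1]{GM}}]\label{lef}
For $F$ in a dense Zariski open subset of $\Lambda^r$ the variety $X_F$ is
smooth and irreducible of dimension $n$, and the pair $(P,X_F)$ is
$n$-connected.
\end{prop}

In particular $H^i(P,X_F)=0$ for $i\leq n$ with any constant coefficients.
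By the universal coefficient theorem the map
\begin{equation}\label{torsfree}
H^{n+1}(P,X_F;\Z)\to H^{n+1}(P,X_F;\Q)
\end{equation}
is injective.

We say that a property holds for \textit{very general} $F$ if it holds
outside a countable union of nowhere dense, locally closed complex
analytic subsets of $\Lambda^r$. If $\Lambda$ is the complexification of a
real vector space, such a union meets the real points in a set of measure
zero.

\begin{theorem}\label{NL}
For very general $F$ and $2k\leq n$, the class in $H^{2k}(X_F,\Z)$ of
every algebraic cycle of codimension $k$ on $X_F$ is the restriction of a
class in $H^{2k}(P,\Z)$.
\end{theorem}

For very ample systems on projective varieties, statements of this type
are classical, see \cite{Sp}; for divisors on normal threefolds see
\cite{RS}. Our $P$ is not compact, and we have no control over the
boundary. We therefore avoid vanishing cycles and compute monodromy
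invariants on the fibre square, a device which we borrow from \cite{Vo}.

\begin{proof}
For $2k<n$ this follows from Proposition \ref{lef}. So let $n=2k\geq2$.
Until the last step we use rational coefficients.

Choose a smooth projective compactification $\wl P$ of $P$, with simple
normal crossing boundary, on which $P\to\P(\Lambda^*)$ and
$\psi=(1:x_1:\dots:x_{n+r})$ extend to morphisms. Let $L$ be the pull-back
of $\cO(1)$ from $\P(\Lambda^*)$. Then $\Lambda$ is a base point free
space of sections of $L$. Let $\wl X_F\subset\wl P$ be the zero scheme of
$F$. There is a dense Zariski open $T\subset\Lambda^r$ over which
Proposition \ref{lef} holds and $\wl X_F$ is smooth of dimension $n$ and
transversal to all boundary strata. The pairs $(\wl X_F,X_F)$ form a
topologically locally trivial family over $T$. Put
\[
C_F=H^n(X_F)/H^n(P)\;,\qquad
Q_F=\text{image of } H^n(\wl X_F) \text{ in } C_F\;.
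\]
The restriction maps are morphisms of mixed Hodge structures. So the $Q_F$
form a quotient of the variation of Hodge structure $H^n(\wl X_F)$. This
quotient is polarisable. Hence, as a representation of $\pi=\pi_1(T,F)$,
the space $Q_F$ is self-dual, and it is semisimple by \cite[4.2.6]{De}.

\smallskip
\noindent\textit{Step 1: $Q_F$ has a non-zero part of type $(n,0)$.}
The morphism $\psi$ is generically finite, so
$K_{\wl P}\otimes\psi^*\cO(n+r+1)$ has a non-zero section. By the second
condition on $\Lambda$, multiplication by $g$ embeds $\psi^*\cO(n+r+1)$ in
$L$. Therefore $K_{\wl P}\otimes L^{r}$ has a non-zero section. It does
not vanish identically on a general $\wl X_F$, and adjunction gives
$H^{n,0}(\wl X_F)\neq0$. Now $Q_F$ is the part of lowest weight $n$ in
$C_F$ \cite[3.2.17]{De}. Its part of type $(n,0)$ is
$H^{n,0}(\wl X_F)/H^{n,0}(\wl P)$, because classes supported on the
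boundary have no component of this type. As $\wl P$ is rational,
$H^{n,0}(\wl P)=0$.

\smallskip
\noindent\textit{Step 2: $Q_F$ is an irreducible representation of $\pi$.}
By semisimplicity and self-duality it suffices to show that
$\End_\pi(Q_F)\cong(Q_F\otimes Q_F)^\pi$ has dimension at most one.
Again by semisimplicity, an invariant element lifts to an invariant class
\[
\theta\in H^n(\wl X_F)\otimes H^n(\wl X_F)\subset
H^{2n}(\wl X_F\times\wl X_F)\;.
\]
Consider the scheme of triples $(a,b,F')\in\wl P\times\wl P\times\Lambda^r$
with $a,b\in\wl X_{F'}$. It has an open subset $\cZ$ given by $F'\in T$,
which is smooth and projective over $T$. It has a second open subset
$\cZ'$ given by $(a,b)\in(P\times P)\setminus\Delta_P$, where $\Delta_P$
is the diagonal. As $\Lambda$ separates the points of $P$, the set $\cZ'$
is a vector bundle over $(P\times P)\setminus\Delta_P$. Both open sets are
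smooth and irreducible, and they meet. So a smooth compactification of
$\cZ\cup\cZ'$ is also one of $\cZ$. By the theorem of the fixed part
\cite[4.1.1]{De}, $\theta$ is the restriction of a class on $\cZ\cup\cZ'$.

On $\cZ'$ this class is pulled back from $(P\times P)\setminus\Delta_P$.
The diagonal has codimension $n+r>n$, so the class even comes from some
$\alpha\in H^{2n}(P\times P)$. Thus $\theta$ and $\alpha$ agree on the
complement of the diagonal in $X_F\times X_F$. As $X_F$ is irreducible of
dimension $n$, we get
\[
\theta=\alpha+c\,[\Delta_{X_F}]\quad\text{in } H^{2n}(X_F\times X_F)
\]
for some $c\in\Q$. Take the K\"unneth component of bidegree $(n,n)$ and
project it to $C_F\otimes C_F$. This kills $\alpha$. So
$(Q_F\otimes Q_F)^\pi$ lies in the span of the image of $[\Delta_{X_F}]$.

\smallskip
\noindent\textit{Step 3.}
On the universal cover of $T$, the locus where a given flat rational
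section of $Q$ has type $(k,k)$ is a closed analytic subset. There are
countably many sections. Let $F$ lie outside the images of all those loci
which are proper subsets. Then the Hodge classes in $Q_F$ are the values
of the sections which have type $(k,k)$ everywhere, so they form a
subrepresentation. It is proper by Step 1, hence zero by Step 2.

The closure in $\wl X_F$ of a cycle $Z$ of codimension $k$ on $X_F$ gives
a Hodge class in $Q_F$. So the class of $Z$ vanishes in
$C_F\subset H^{n+1}(P,X_F;\Q)$. By the injectivity of \eqref{torsfree} its
integral class maps to zero in $H^{n+1}(P,X_F;\Z)$, and therefore extends
to $P$.
\end{proof}

\section{Construction of the models}

We start from the following data:
\begin{itemize}
\item an affine model $U$ of $M$;
\item a smooth affine real variety $V$, with $V_\C$ irreducible and
rational;
\item a morphism $\gamma\colon U\to V$ such that the tangent bundle $T_U$
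is isomorphic to $\gamma^*\mathcal T$ for a vector bundle $\mathcal T$ on
$V$;
\item a Zariski closed subset $N\subset U$, possibly empty, all of whose
components have codimension at least $c\geq1$.
\end{itemize}
The first step makes $U$ a complete intersection, without adding
cohomology to that of $V$.

\begin{lemma}\label{ambient}
There are a smooth affine real variety $W$ of dimension $n+r$ with $r>n$,
a closed embedding $U\subset W$ and a morphism $p\colon W\to V$ extending
$\gamma$, with the following properties.
\begin{enumerate}
\item $W_\C$ is irreducible and rational.
\item The ideal of $U$ is generated by $r$ functions $f_1,\dots,f_r$.
\item For $i\leq n$ the map $p\colon(W\setminus N)(\C)\to V(\C)$ induces
isomorphisms on $H^i(\,\cdot\,,\Z)$ and on $H^i_\Gamma(\,\cdot\,,\Z/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $V$ is affine, there is a bundle $\mathcal F$ with
$\mathcal F\oplus T_V$ trivial. Let $W_1$ be the product of the total
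space of $\mathcal T\oplus\mathcal F$ with an affine space $\A^b$. We embed
$U$ in $W_1$, using $\gamma$ followed by the zero section, and a closed
embedding of $U$ in $\A^b$. Exact sequences of vector bundles on affine
varieties split. So $T_{W_1}$ is the sum of the pull-back of $\mathcal T$
and a trivial bundle, and the normal bundle of $U$ is stably trivial.
After increasing $b$ it is trivial, of rank $s>n$.

Let $I$ be the ideal of $U$ in $W_1$, and lift a basis of $I/I^2$ to
$f_1,\dots,f_s\in I$. We add to the $f_i$ general real linear combinations
of a finite set of generators of $I^2$. These generators have no common
zero outside $U$. So now the common zeros of the $f_i$ outside $U$ form a
set of codimension at least $s$. By Nakayama's lemma there is an
$h\in1+I$ with $hI\subset(f_1,\dots,f_s)$. The closed set
$Y=\{h=f_1=\dots=f_s=0\}$ is disjoint from $U$, hence of codimension at
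least $s$. We remove it with Jouanolou's trick: put
\[
W=\{y_0h+y_1f_1+\dots+y_sf_s=1\}\subset W_1\times\A^{s+1}\;.
\]
This affine variety is a Zariski locally trivial $\A^s$-bundle over
$W_1\setminus Y$, which gives (1). The $r=2s$ functions
$f_1,\dots,f_s,y_1,\dots,y_s$ define in $W$ the scheme with coordinate
ring $\R[W_1][1/h]/(f_1,\dots,f_s)=\R[U]$. This gives the embedding and
(2).

The map $W\setminus N\to V$ is a composition of bundles of affine spaces
and of two open embeddings of smooth varieties, with complements of
codimension greater than $n$. Each of these maps induces isomorphisms on
ordinary and on equivariant cohomology in degrees at most $2n$.
\end{proof}

Next we perturb the equations $f=(f_1,\dots,f_r)$. Let $x_1,\dots,x_m$ be
the coordinates of a closed embedding $W\subset\A^m$, and put
$q=1+x_1^2+\dots+x_m^2$. Let $g_1,\dots,g_l$ generate the ideal of $N$ in
$W$; if $N$ is empty we take $g_1=1$. Let $\Lambda_0$ be the real span of
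the products of the $g_j$ with the monomials in $x$ of degree at most
$n+r+1$.

The function $|f|$ vanishes on $W(\R)$ only along the compact set $M$. A
continuous semialgebraic function on a closed semialgebraic set has
polynomial growth \cite[Proposition 2.6.2]{BCR}. So there is an $e\geq1$
such that $g/(q^e|f|)$ is bounded outside every neighbourhood of $M$ in
$W(\R)$, for all $g\in\Lambda_0$. We put
\[
\Lambda=\Lambda_0+\R\,q^ef_1+\dots+\R\,q^ef_r\;,\qquad
F^0=q^ef\in\Lambda^r\;.
\]
All elements of $\Lambda$ vanish on $N$. The complexification of $\Lambda$
is large on $P=(W\setminus N)_\C$, since that of $\Lambda_0$ already is.
For $F\in\Lambda^r$ let $\cX_F$ be the open part of the zero scheme of $F$
in $W$ on which $dF_1,\dots,dF_r$ are independent. The $\cX_F$ are the
fibres of a smooth morphism $\cX\to\Lambda^r$. Near its real points
$\cX_{F^0}$ coincides with $U$.

\begin{lemma}\label{stable}
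For $F$ in a small ball around $F^0$ there is a diffeomorphism
$\cX_F(\R)\cong M$ with the following properties. The restriction of $p$
to $\cX_F(\R)$ is homotopic to $\gamma|_M$. Every subvariety of $N$ or of
$N_\C$ defines the same cohomology class on $M$, whether it is considered
in $U$ or in $\cX_F$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a compact neighbourhood of $M$ in $W(\R)$ on which $F^0$
is a submersion. By the choice of $e$, for $F$ close to $F^0$ we have
$|F-F^0|<|F^0|$ outside the interior of $\Omega$. So $F$ has no real zeros
there. On $\Omega$ the map $F$ is still a submersion. Hence $\cX(\R)$ is
proper over a small ball around $F^0$, and it is a trivial bundle over the
ball by Ehresmann's theorem. A trivialisation gives the diffeomorphism and
the homotopy.

For a subvariety $Z$ of $N$ or $N_\C$, the cycle
$(Z\times\Lambda^r)\cap\cX$ is flat over $\Lambda^r$. Its class restricts
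on each fibre to the class of $Z\cap\cX_F$. So the restrictions to the
real loci correspond under the trivialisation.
\end{proof}

In the next statement $\gamma^*$ denotes pull-back to $M$. We write
$B^k\subset H^k(M,\Z/2)$ for the span of the classes of the components of
$N$ of codimension $k$ in $U$. We define $B^{2k}_\C\subset H^{2k}(M,\Z)$
in the same way from the components of $N_\C$.

\begin{theorem}\label{main}
There are a model $X$ of $M$ and a morphism $p\colon X\to V$, homotopic to
$\gamma$ on $M$, such that the following holds.
\begin{enumerate}
\item The classes of the subvarieties of $N$ lie in $H^*_\alg(X)$, and
those of the subvarieties of $N_\C$ lie in $H^*_\C(X)$.
\item For $k\leq\min(c,n/2)$ one has
\[
H^k_\alg(X)\subset\gamma^*H^k(V(\R),\Z/2)+B^k\;,\qquad
H^{2k}_\C(X)\subset\gamma^*H^{2k}(V(\C),\Z)+B^{2k}_\C\;.
\]
\item If $N$ is empty and $V(\C)$ has no integral cohomology in odd
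degrees, then $K_\alg(X)\subset\gamma^*K(V(\C))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a real $F$ in the ball of Lemma \ref{stable} for which Proposition
\ref{lef} and Theorem \ref{NL} hold. This excludes only a set of measure
zero. Put $X=\cX_F$. Then $(X\setminus N)_\C=X_F$. This is irreducible and
dense in $X_\C$, so $X$ is a model. Lemma \ref{stable} gives the homotopy
and (1).

We prove (2). Let $Z$ be a cycle of codimension $k$ on $X_\C$. By Theorem
\ref{NL} and Lemma \ref{ambient} there is an $\alpha\in H^{2k}(V(\C),\Z)$
such that $\cl(Z)-p^*\alpha$ vanishes on $X_F$. The complement $N\cap X$
has codimension at least $k$. By purity $\cl(Z)-p^*\alpha$ is therefore a
combination of the classes of its complex components of codimension $k$.
Restricting to $M$ gives the second inclusion.

Now let $Z$ be a cycle of codimension $k$ on the real variety $X$. The
cohomology of the pair $(P,X_F)$ vanishes in degrees at most $n$, and
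$2k\leq n$. So the Hochschild--Serre spectral sequence shows that
\[
H^{2k+1}_\Gamma(P,X_F;\Z/2)\to H^{2k+1}(P,X_F;\Z/2)
\]
is injective. The coboundary of $\cl_\Gamma(Z)|_{X_F}$ maps to zero on the
right, by Theorem \ref{NL} reduced modulo $2$. Hence
$\cl_\Gamma(Z)|_{X_F}$ extends to an equivariant class on $P$. By Lemma
\ref{ambient} it comes from some $\alpha\in H^{2k}_\Gamma(V(\C),\Z/2)$.

The cohomology of $X(\C)$ with supports in $N$ vanishes below degree $2k$.
So the equivariant group with supports in degree $2k$ is the invariant
part of the ordinary one. It is spanned by the classes of the components
$N_j$ of $N\cap X$ of codimension $k$. We obtain
\[
\cl_\Gamma(Z)=p^*\alpha+\sum a_j\cl_\Gamma(N_j)
\]
with $a_j\in\Z/2$. Applying the natural map \eqref{component} gives the
first inclusion.

For (3), note that now $X_\C=X_F$ is smooth and affine of dimension $n$.
So its cohomology vanishes above degree $n$. Let $D\subset K(X(\C))$ be
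the sum of $p^*K(V(\C))$ and the image of $K_0(X_\C)$. We show that
$D=p^*K(V(\C))$, using the filtration $\Fil$ by skeleta and the
Atiyah--Hirzebruch spectral sequence \cite{AH}.

An element $\theta\in D\cap\Fil^{2j}$ is represented modulo $\Fil^{2j+2}$
by a class $y\in H^{2j}(X(\C),\Z)$, whose rational image is
$\ch_j(\theta)$. We claim that $y$ comes from $V(\C)$. For $2j>n$ it is
zero. For $2j<n$ the claim follows from Proposition \ref{lef} and Lemma
\ref{ambient}. For $2j=n$ the class $\ch_j(\theta)$ is a rational
combination of algebraic classes and classes from $V(\C)$. By Theorem
\ref{NL} the coboundary of $y$ vanishes rationally, and by
\eqref{torsfree} it vanishes. This proves the claim.

The spectral sequence of $V(\C)$ degenerates, as there is no odd
cohomology. So there is a $\theta'\in\Fil^{2j}K(V(\C))$ with
$\theta-p^*\theta'\in D\cap\Fil^{2j+2}$. The filtration is finite, and (3)
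follows by induction.
\end{proof}

We apply the theorem to an affine version of the Grassmannian. Let $E$ be
the variety of idempotent matrices of a given size and rank. It is smooth
and affine. Taking the image of a matrix makes it a bundle of affine
spaces over a Grassmannian. Every vector bundle on the affine variety $U$
is the pull-back of the tautological bundle under a morphism to such an
$E$.

A vector bundle $\eta$ on $U_\C$ gives in the same way a morphism from $U$
to the Weil restriction of $E_\C$. The complexification of this Weil
restriction is $E_\C\times E_\C$. Its two tautological bundles pull back
on $M$ to $\eta$ and to the conjugate bundle $\bar\eta$.

Given finitely many bundles on $U$ and $U_\C$, among them $T_U$, we let
$\gamma\colon U\to V$ be the product of these morphisms, and say that
$\gamma$ \textit{classifies} the bundles. They remain algebraic on the
model $X$ of Theorem \ref{main}, being pull-backs under $p$. The space
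$V(\C)$ is homotopy equivalent to a product of complex Grassmannians. So
it has no odd cohomology. Its cohomology ring is generated by the Chern
classes, and its $K$-ring by the exterior powers, of the tautological
bundles. If only real bundles are classified, $H^*(V(\R),\Z/2)$ is
generated by the Stiefel--Whitney classes of the tautological bundles.

\begin{proof}[Proof of Theorem \ref{thmK}]
Let $A$ be a $\lambda$-subring containing $TM\otimes\C$. As a group it is
generated by $1$ and finitely many complex vector bundles $\eta_i$. If
$\eta_i$ has rank $a$, then
$\bar\eta_i\cong\lambda^{a-1}\eta_i\otimes(\det\eta_i)^{-1}$. The inverse
of $\det\eta_i$ is the finite sum $\sum_j(1-\det\eta_i)^j$. Therefore
$\bar\eta_i\in A$.

By Theorem \ref{NT} there is an affine model $U$ on which all $\eta_i$ are
algebraic. Let $\gamma$ classify $T_U$ and the $\eta_i$. Then
$\gamma^*K(V(\C))=A$. Theorem \ref{main} with empty $N$ gives a model with
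$A\subset K_\alg(X)\subset A$.
\end{proof}

Theorem \ref{main} keeps each component of $N$ separately. To prescribe a
group of cycle classes we therefore need irreducible representatives.
They are provided by a standard linkage argument.

\begin{lemma}\label{irred}
Let $U$ be a smooth, geometrically irreducible affine variety of dimension
$n$ over $\R$ or $\C$. For $0<k<n$ every element of $\CH^k(U)$ is the
class of an irreducible subvariety.
\end{lemma}

\begin{proof}
Let $Z\subset U$ be reduced of pure codimension $k$. The products of
generators of its ideal with $1$ and with affine coordinates span a linear
system which embeds $U\setminus Z$. Take $k$ general members. They
generate the ideal of $Z$ at its generic points. By Bertini's theorem they
cut out on $U\setminus Z$ a smooth irreducible variety of dimension
$n-k\geq1$. Let $Z'$ be its closure. Then $[Z]+[Z']$ is the top Chern
class of a trivial bundle, so $[Z']=-[Z]$. There are infinitely many
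choices for $Z'$.

Hence the set of classes of irreducible subvarieties is stable under
change of sign, and each of its elements has infinitely many
representatives. Taking for $Z$ the union of two different subvarieties,
we see that it contains $-a-b$ whenever it contains $a$ and $b$. So it is
a subgroup, and it contains the generators of $\CH^k(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmH}]
Choose an affine model $U$ on which $G$ is algebraic, and let $\gamma$
classify $T_U$. By Lemma \ref{irred} the group $G$ is generated by the
classes of finitely many irreducible subvarieties of $U$, respectively of
$U_\C$.

In case (1) let $N$ be their union, so $B^k=G$. In case (2) let $N$ be the
union of these subvarieties and their conjugates. Complex conjugation is
the identity on $M$, so conjugate subvarieties have the same class on $M$
up to the sign $(-1)^k$. Thus $B^{2k}_\C=G$. Theorem \ref{main} with $c=k$
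gives $G\subset H^k_\alg(X)\subset\SW^k(M)+G=G$ in the first case, and
$G\subset H^{2k}_\C(X)\subset\Ch^{2k}(M)+G=G$ in the second.
\end{proof}

For classes coming from vector bundles we can treat all degrees at once.

\begin{cor}\label{rings}
\leavevmode
\begin{enumerate}
\item Let $A\subset H^*(M,\Z/2)$ be generated by the Stiefel--Whitney
classes of finitely many real vector bundles, among them $TM$. There is a
model with $A\subset H^*_\alg(X)$ and $H^k_\alg(X)=A^k$ for all
$k\leq n/2$.
\item Let $A\subset H^*(M,\Z)$ be generated by the Chern classes of
finitely many complex vector bundles, among them $TM\otimes\C$. There is a
model with $H^*_\C(X)=A$.
\end{enumerate}
In particular, a class modulo $2$ of degree at most $n/2$ is algebraic on
every model if and only if it lies in $\SW^*(M)$.
\end{cor}

\begin{proof}
Make the bundles algebraic by Theorem \ref{NT}, let $\gamma$ classify them
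together with $T_U$, and take $N$ empty. In (2) note that
$c_i(\bar\eta)=(-1)^ic_i(\eta)$.
\end{proof}

In two further cases realisability is understood, and Theorem \ref{thmH}
becomes completely explicit. The second one removes the orientability
assumption from Theorem \ref{BK}, and adds dimension four.

\begin{cor}\label{explicit}
\leavevmode
\begin{enumerate}
\item If $n=2k$, every subgroup of $H^k(M,\Z/2)$ containing $\SW^k(M)$ is
of the form $H^k_\alg(X)$.
\item If $n\geq4$, a subgroup of $H^2(M,\Z/2)$ is of the form
$H^2_\alg(X)$ if and only if it contains $w_1(M)^2$ and $w_2(M)$ and
consists of second Stiefel--Whitney classes of vector bundles.
\end{enumerate}
\end{cor}

\begin{proof}
In the middle dimension every class modulo $2$ is represented by a
submanifold \cite[Th\'eor\`eme II.26]{Th}, so the whole group is
realisable. This gives (1).

Stiefel--Whitney classes are realisable by Theorem \ref{NT}. Conversely,
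let $U$ be an affine model. A subvariety $Z$ of codimension two has
$c_1(\cO_Z)=0$ and $c_2(\cO_Z)=-[Z]$ \cite[Example 15.3.1]{Fu}. Every
element of $K_0(U)$ is the difference of a vector bundle and a trivial
bundle. So every element of $H^2_\alg(U)$ is $w_2$ of an algebraic bundle
with $w_1=0$. This gives (2).
\end{proof}

We can also prescribe the first groups while keeping a whole ring
algebraic. This is the question treated in \cite{Ku2} for spin manifolds
and degrees at most two.

\begin{cor}
Let $n\geq4$, and let $A\subset H^*(M,\Z/2)$ be a realisable graded
subring containing $w_1(M)$ and $w_2(M)$. There is a model with
$A\subset H^*_\alg(X)$ and $H^k_\alg(X)=A^k$ for $k\leq2$. If $n\geq6$ and
$\Sq^1A^2\subset A^3$, one can have equality also for $k=3$.
\end{cor}

\begin{proof}
Let $U$ be an affine model on which $A$ is algebraic. Choose algebraic
line bundles whose classes $w_1$ span $A^1$. As in the previous proof,
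choose algebraic bundles with $w_1=0$ whose classes $w_2$ span $A^2$. Let
$\gamma$ classify all these bundles and $T_U$. Then
$\gamma^*H^k(V(\R),\Z/2)=A^k$ for $k\leq2$. Under the extra assumption,
Wu's formula $w_3=\Sq^1w_2+w_1w_2$ gives
$\gamma^*H^3(V(\R),\Z/2)\subset A^3$.

Let $N$ be a union of irreducible subvarieties representing bases of the
$A^k$ with $3\leq k<n$, and apply Theorem \ref{main} with $c=3$. The class
of a point is algebraic on every model.
\end{proof}

The bound $k\leq n/2$ enters because a real class of degree $k$ is read
off from a class of degree $2k$ on the complex points, where the Lefschetz
theorems stop at degree $n$. We do not know whether Theorem \ref{thmH}(1)
holds for $n/2<k<n$. For the same reason our method does not give the
analogue of Theorem \ref{thmK} for real vector bundles. Complex bundles
and complex cycles are not affected, since for them only degrees up to $n$
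matter.

\section{Two specific examples}

We first list all possibilities for the complex projective plane, viewed
as a real manifold of dimension four. We identify Chern classes with
integers.

\begin{prop}
For every model of $M=\C\P^2$ there is an integer $a\geq0$ such that the
complex vector bundles with an algebraic structure are exactly
\begin{enumerate}
\item those with $c_1\in a\Z$, or
\item those with $c_1\in3a\Z$ and $c_2\in3\Z$.
\end{enumerate}
Both cases occur for every $a$.
\end{prop}

\begin{proof}
We have $K(M)=\Z[x]/(x^3)$, where $1+x$ is the hyperplane bundle. The
class of $TM\otimes\C$ is $3(1+x)+3(1+x)^{-1}-2=4+3x^2$. An element
$y=ux+vx^2$ has $c_1(y)=u$ and $c_2(y)=\binom u2-v$. From
$\psi^2(x)=2x+x^2$ and $2\lambda^2(y)=y^2-\psi^2(y)$ we find
\[
yy'=c_1(y)c_1(y')\,x^2\;,\qquad \lambda^2(y)+y=c_2(y)\,x^2\;.
\]
The element $\lambda^2(y)+y$ is the second $\gamma$-operation of $y$, and
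the higher ones vanish for dimension reasons. So for a subgroup $B$ of the
reduced $K$-group, $\Z\oplus B$ is a $\lambda$-subring if and only if $B$
contains the two displayed elements for all $y,y'\in B$. By Theorem
\ref{thmK} we have to list such $B$ with $3x^2\in B$.

If $x^2\in B$, there is no further condition, and $B$ is determined by
$c_1(B)$. This is case (1). Otherwise $B\cap\Z x^2=3\Z x^2$. Then the
conditions say that $c_1$ and $c_2$ are divisible by $3$ on $B$, which is
case (2).
\end{proof}

In particular, there is a model on which no non-trivial complex line
bundle is algebraic, and on which $c_2$ of every algebraic bundle is
divisible by $3$. On no model is $c_2$ always divisible by a larger number.

For real projective space let $u$ generate $H^1(\R\P^n,\Z/2)$, and write
$n+1=2^vm$ with $m$ odd.

\begin{prop}
The class $u^k$ is algebraic on every model of $\R\P^n$ if $2^v$ divides
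$k$. For each $j$ with $0\leq j\leq v$ there is a model on which, for all
$k\leq n/2$, the class $u^k$ is algebraic if and only if $2^j$ divides
$k$.
\end{prop}

\begin{proof}
The total Stiefel--Whitney class is $(1+u)^{n+1}=(1+u^{2^v})^m$. So
$\SW^*(\R\P^n)$ is generated by $u^{2^v}$. The sum of $2^j$ copies of the
tautological line bundle has total class $1+u^{2^j}$. Apply Corollary
\ref{rings} to this bundle and the tangent bundle.
\end{proof}

On the standard model of $\R\P^{15}$ every class is represented by a
linear subspace. Taking $j=v=4$ we obtain a model on which every algebraic
subset of codimension $1,\dots,7$ is homologous to zero modulo $2$.

\end{document}
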